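\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newcommand{\F}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathscr C}\newcommand{\cG}{\mathscr G}\newcommand{\cO}{\mathcal O}
\newcommand{\fX}{\mathfrak X}\newcommand{\fm}{\mathfrak m}
\newcommand{\bA}{\mathbb A}\newcommand{\Gm}{\mathbb G_m}\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathrm{CC}}\newcommand{\CL}{\mathrm{CC}^{\log}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\CH}{\mathrm{CH}}\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\rank}{\operatorname{rank}}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
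\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}
\begin{document}
\title[Log-characteristic cycles in characteristic $p$]{Log-characteristic cycles and cleanliness for \'etale sheaves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth variety over a perfect field of characteristic $p>0$, and let $D$ be a divisor with simple normal crossings. To every constructible complex on $X-D$, with no condition on its ramification, we attach a cycle with integer coefficients in the logarithmic cotangent bundle. We prove that its intersection with the zero section is the characteristic class, and so computes the Euler characteristic. For a lisse sheaf, we show that this cycle is given by the refined Swan conductors wherever the sheaf is clean. This proves the conjecture of Abbes and Saito on clean sheaves, in every rank and dimension.
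\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth proper variety of dimension $n$ over a perfect field $k$ of characteristic $p>0$. Let $D=\bigcup D_j$ be a divisor with simple normal crossings, and put $U=X-D$. Let $\F$ be a lisse sheaf of rank $d$ on $U$, with coefficients in a finite field of characteristic $\ell\ne p$. We want to compute
\[
\chi_c(U,\F)=\sum_i(-1)^i\dim H^i_c(U_{\bar k},\F).
\]
On a curve, the Grothendieck--Ogg--Shafarevich formula gives
\[
\chi_c(U,\F)=d\,\chi_c(U)-\sum_{x\in D(\bar k)}\mathrm{Sw}_x(\F).
\]

Kato \cite{Ka} found the shape of the answer in higher dimension. For a \emph{clean} sheaf of rank one, the refined Swan conductors define a cycle in the logarithmic cotangent bundle $T^*X(\log D)$, whose intersection with the zero section is $\chi_c(U,\F)$. Saito \cite{Sa1} extended this to clean sheaves with a single slope along each $D_j$. Abbes and Saito conjectured the formula for all clean sheaves \cite[Conjecture 1.13]{AS}. In these works the cycle is \emph{defined} by data at the generic points of $D$, so it can be right only under a cleanliness hypothesis. It is not known in general that a sheaf becomes clean after blowing up.

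For flat connections in characteristic zero, Xiao \cite{Xi} proceeded differently. He defined a log-characteristic cycle intrinsically, using logarithmic $\mathcal D$-modules, and proved that it equals the cycle of refined irregularities when the connection is clean. He noted that the theory in characteristic $p$ had no such intrinsic cycle, and he expected his notion of cleanliness to carry over. Beilinson \cite{Be} and Saito \cite{Sa2} have since constructed a characteristic cycle $\CC$ in the \emph{ordinary} cotangent bundle; see also \cite{Abe,SXY}. That cycle does not record the direction of a refined Swan conductor with nonzero residue. For its relation to Kato's cycle in rank one, see \cite{Ya}.

\vspace{5pt}
This paper constructs the logarithmic theory. Properness of $X$ is needed only to take degrees.

(1) Every constructible complex $\F$ on $U$ has a canonical conical $n$-cycle $\CL(\F)$ in $T^*X(\log D)$, with integer coefficients. It is additive and \'etale local, it extends $\CC(\F)$, and it is effective if $\F$ is perverse (Corollary~\ref{C:basic}).

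(2) Its intersection with the zero section equals that of $\CC(j_!\F)$ in $\CH_0(X)$, where $j\colon U\to X$ is the inclusion. Hence $\chi_c(U,\F)=(\CL(\F),[X])$, for arbitrary ramification (Theorem~\ref{T:index}).

(3) If $\F$ is lisse, $(-1)^n\CL(\F)$ is the cycle of refined Swan conductors plus an effective cycle lying over the points where $\F$ is not clean (Theorem~\ref{T:main}).

The conjecture of Abbes and Saito follows (Corollary~\ref{C:AS}). So does the analogue of Xiao's formula, without his positivity hypothesis (Corollary~\ref{C:EP}): if $\F$ is clean in his sense, with slope divisors $R_1\ge\dots\ge R_d$, then
\begin{equation}\label{E:EP}
\chi_c(U,\F)=(-1)^n\sum_{i=1}^d\deg\big(c(\Omega^1_X(\log D))\,(1-R_i)^{-1}\cap[X]\big).
\end{equation}

\vspace{5pt}
The proof has to overcome three difficulties.

(a) There are no lattices to filter, and the Milnor formula does not apply directly, because the differential of a regular function has no residues. We therefore work over a valued field, on the annuli where the equations of the $D_j$ have prescribed valuations $w_j$. Each annulus has a smooth model whose cotangent bundle is the logarithmic one. On it we construct a \emph{non-conical} cycle, the spectral cycle, which measures the frequencies of the sheaf at a fixed scale. Then $\CL(\F)$ is the sum of the images of these cycles over all $w$.

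(b) For the same reason, Lefschetz pencils do not yield the index formula. Instead we assemble the spectral cycles into a family over a toric variety. The cycles $\CC(j_!\F)$ and $\CL(\F)$ appear on two quotients of one variety by a torus. The difference of their classes comes from sheaves that are tame along torus orbits, and it vanishes.

(c) Cleanliness involves only the refined Swan conductors at the generic points of $D$, and it must control $\CL(\F)$ at all points. We compute the spectral cycles near the coordinate axes of the space of $w$, and propagate the answer by convexity.

\vspace{5pt}
Several ideas come from earlier work. Twisting by $\cL(g/\varepsilon)$ to localize a sheaf is Laumon's stationary phase method \cite{La}. Abe \cite{Abe} used this twist, with modifications of the base and relative cycles, to reconstruct $\CC$, and our Section~\ref{S:spectral} is close in spirit to his work. Bounding dimensions with test functions of higher degree is Beilinson's idea \cite{Be}. Our integrality argument adapts that of Beilinson and Deligne in \cite{Sa2}. The convexity argument in (c) follows Xiao's \cite{Xi}. We prove nothing about the existence of clean models.

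\subsubsection*{Structure of the paper}
Section~1 constructs spectral cycles and log-characteristic cycles, and proves the index formula. Section~2 relates these cycles to refined Swan conductors and defines cleanliness. Section~3 computes $\CL$ for clean sheaves.

\subsection*{Notation and convention}
The field $k$ is perfect of characteristic $p$. A \emph{smooth pair} $(X,D)$ is a smooth separated $k$-variety of pure dimension $n$ with a simple normal crossings divisor $D=D_1\cup\dots\cup D_m$. We put $D_I=\bigcap_{i\in I}D_i$.

Coefficients lie in a finite field $\Lambda$ of characteristic $\ell\neq p$, which we enlarge freely. We write $\cL(f)$ for the Artin--Schreier sheaf of a function $f$, and ULA for universally locally acyclic. The cycle $\CC$ is characterized by the Milnor formula $-\mathrm{dimtot}\,\phi_a(G,g)=(\CC(G),dg)_a$ of \cite[Theorem 5.9]{Sa2}. Intersection with the zero section of a vector bundle is denoted by $0^!$.

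\section{Log-characteristic cycles}

\subsection{Nearby cycles over valuation rings}

\subsubsection{Setup}
A \emph{valued field} is an algebraically closed field $K\supset k$ with a valuation of any rank, trivial on $k$. We write $V,\fm,\kappa$ for its valuation ring, maximal ideal and residue field, and a bar for reduction. A \emph{valued point} of a scheme is a point with values in some $V$. Its \emph{centre} is its reduction.

Let $\fX$ be separated and of finite presentation over $V$. By \cite[1.7--1.9]{HS}, every $G\in D^b_c(\fX_K)$ has a unique ULA extension to $\fX$, namely its direct image. Moreover, a ULA complex over a filtered colimit of rings descends to a finite level. Let $\Psi(G)$ be the restriction of the extension to $\fX_\kappa$. We use the following properties.
\begin{itemize}
\item[($\Psi$1)] $\Psi$ commutes with extension of valued fields, smooth pull-back, proper push-forward and external products. It preserves perversity.
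\item[($\Psi$2)] If $V'\subset V$ is the preimage of a valuation ring $\bar V'$ of $\kappa$, then $\Psi_{V'}=\Psi_{\bar V'}\circ\Psi_V$.
\item[($\Psi$3)] If $M$ is ULA over a $V$-scheme $B$ and $N\in D^b_c(B_K)$, then $\Psi(M\otimes N)=M_\kappa\otimes\Psi(N)$.
\item[($\Psi$4)] If $\fX$ is smooth, $0\ne\delta\in\fm$ and $d\bar h(a)\ne0$, then $\Psi(\cL(h/\delta))_a=0$ \cite[1.3.1.2]{La}.
\end{itemize}

The next lemma is a form of Orgogozo's theorem \cite{Or}.

\begin{lemma}\label{L:unif}
Let $B$ be an integral scheme, flat and of finite type over $k$ or over $V$. Let $B^\circ$ be a dense open subset of $B$, or of $B_K$. Let $Y\to B$ be separated and of finite presentation, and let $M$ be a ULA complex on $Y\times_BB^\circ$.

There exist a projective model $B'\to B$ of a finite normal extension of the function field, a finite open cover $(B'_i)$ of $B'$, and ULA complexes $M_i$ on $Y\times_BB'_i$ generically isomorphic to $M$, with the following property. For every valued point $b$ of $B_i'$ with generic point over $B^\circ$, we have $\Psi(M_b)\simeq (M_i)_{\bar b}$.
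\end{lemma}
\begin{proof}
Let $\Omega$ be an algebraic closure of the function field. For each valuation ring of $\Omega$ with centre on $B$, the complex $M_\Omega$ has a ULA extension over that ring, hence over a finitely generated subalgebra. The Riemann--Zariski space is quasi-compact, so there are finitely many such algebras $A_i$ such that each of these valuation rings contains one. Choose $B'$ dominating projective closures of the $\Spec A_i$, and let $B'_i$ be the preimage of $\Spec A_i$.

At a geometric point of $B'_i$ over $B^\circ$, both $M$ and $M_i$ are the nearby cycles of $M_\Omega$ along a valuation centred there. So the pull-back of $M_i$ by $b$ is the ULA extension of $M_b$.
\end{proof}

\begin{lemma}\label{L:fibre}
Let $A$ be a $K$-variety, $N\in D^b_c(\fX_K\times A)$ and $a\in\fX(\kappa)$. Suppose that $\Psi(N_b)_a=0$ for every point $b$ of $A$ in a valued extension of $K$. Then $\Psi(\pr_!N)_a=0$, where $\pr$ is the projection to $\fX_K$.
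\end{lemma}
\begin{proof}
By noetherian induction we may assume that $A$ is integral and shrink it at will. Apply Lemma~\ref{L:unif} to a projective $V$-model $B$ of $A$. Let $q\colon A'\to A$ be the restriction of $B'$, and $u\colon A'\to B'_K$ the inclusion. After shrinking, $q$ is a Galois \'etale cover up to a universal homeomorphism, and $u_!q^*N\simeq M_i\otimes u_!\Lambda$ over $B'_{i,K}$.

Every point of $B'_\kappa$ is the centre of a valued point with generic point in $A'$. So $M_i$ vanishes on $\{a\}\times B'_{i,\kappa}$. By ($\Psi$3) and proper base change, $\Psi(\pr_!(N\otimes q_*\Lambda))_a=0$. The sheaf $\Lambda$ has a left resolution by finite sums of copies of $q_*\Lambda$, and our functor has finite cohomological amplitude. The lemma follows.
\end{proof}

\subsection{Spectral cycles}\label{S:spectral}

\subsubsection{Setup}
Let $\fX$ be smooth of relative dimension $n$ over $V$. Fix $0\neq\varepsilon\in\fm$ and $G\in D^b_c(\fX_K)$. A \emph{test function} is a function $g$ on an \'etale $\fX$-scheme, defined over an extension of $V$. Put
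\[
\Phi_g(G)=\Psi(G\otimes\cL(g/\varepsilon)).
\]
Let $Z(G)\subset T^*\fX_\kappa$ be the set of covectors $d\bar g(a)$ for which $\Phi_g(G)_a\neq0$.

Suppose that $x=(x_1,\dots,x_n)\colon\fX\to\bA^n$ is \'etale. A \emph{generic function} is
\begin{equation}\label{E:generic}
g=\sum_i\xi_ix_i+\sum_{i,l}c_{il}\,x_ix_l^p,
\end{equation}
where the coefficients lie in an extension of $V$ and their reductions are algebraically independent over $\kappa$. The graph of $d\bar g$ is the preimage of a generic affine $n$-plane under the quasi-finite map $T^*\fX_\kappa\to\bA^{2n}$, $(a,\xi)\mapsto(x(a)^p,\xi)$. It therefore meets a subvariety defined over $\kappa$ in an empty, nonempty finite, or infinite set, according as the subvariety has dimension $<n$, $=n$ or $>n$. In particular, an $n$-cycle is determined by its intersection with $d\bar g$.

\begin{prop}\label{P:Z}
The set $Z(G)$ is constructible, has dimension at most $n$, and commutes with extension of valued fields. Given \'etale coordinates $x$, it is enough to use the functions $g=\xi\cdot x$ in its definition.
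\end{prop}
\begin{proof}
We may assume that $x$ is given. Let $Z'$ be the set defined by the functions $\xi\cdot x$.

\emph{Step 1: $Z(G)=Z'$.} Suppose that $d\bar g(a)\notin Z'$. We may assume that $g$ and $a$ are defined on $\fX$ over $V$. On $\fX_K\times\fX_K\times\bA^n$, with coordinates $(y,y',\eta)$, consider
\[
N=G(y)\otimes\cL(g(y')/\varepsilon)\otimes\cL\big(\eta\cdot(x(y)-x(y'))\big).
\]
Up to shift and twist, its direct image with compact support along $\eta$ is the restriction of $G\boxtimes\cL(g/\varepsilon)$ to $\{x(y)=x(y')\}$. Near $(a,a)$ this locus is the diagonal, so the nearby cycles at $(a,a)$ are $\Phi_g(G)_a$. For a point $\eta$ over an extension $K'$, we have
\[
\Psi(N_\eta)_{(a,a)}=\Psi(G\otimes\cL(\eta\cdot x))_a\otimes\Psi(\cL(g/\varepsilon-\eta\cdot x))_a .
\]
If $\varepsilon\eta$ is integral and lifts $d\bar g(a)$, the first factor vanishes. Otherwise $g/\varepsilon-\eta\cdot x=h/\delta$ with $\delta\in\fm'$ and $d\bar h(a)\ne0$, and the second factor vanishes by ($\Psi$4). Lemma~\ref{L:fibre} gives $\Phi_g(G)_a=0$.

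\emph{Step 2: constructibility.} Apply Lemma~\ref{L:unif} to $G\otimes\cL(\xi\cdot x/\varepsilon)$, with $B=\bA^n_V$ and $B^\circ=\bA^n_K$. Then $Z'$ is the image of the supports of the $M_i$ over $B'_\kappa$. Since $B'$ is flat over $V$, this description remains valid over any extension of $V$.

\emph{Step 3: the projection $Z'\to\bA^n_\kappa$ has finite generic fibre.} The local ring of $\bA^n_V$ at the generic point of $\bA^n_\kappa$ is a valuation ring, so the fibre of $B'$ over this point is finite. It thus suffices to show that $\Phi=\Phi_{\xi\cdot x}(G)$ has finite support when $\xi\in\bA^n(V')$ has generic reduction.

If not, some cohomology sheaf $\cH$ of $\Phi$ is lisse and nonzero on a smooth connected curve $C\subset\fX_{\kappa'}$. Some coordinate $x_l$ is nonconstant on $C$. Take an extension $V''$ of $V'$ and $\eta\in V''$ with $\bar\eta\notin\kappa'$. Then
\[
\Phi_{\xi\cdot x+\varepsilon\eta x_l}(G)=\Phi\otimes\cL(\bar\eta x_l).
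\]
The point $\xi+\varepsilon\eta e_l$ has the same reduction as $\xi$. So the centre of a lift to $B'$ lies in a finite $\kappa'$-scheme, and the left side descends to $\kappa'$. As $\cH$ and $\cH\otimes\cL(\bar\eta x_l)$ both descend, a finite cover of $C$ defined over $\kappa'$ trivializes $\cL(\bar\eta x_l)$. It then trivializes $\cL(cx_l)$ for the infinitely many conjugates $c$ of $\bar\eta$ over $\kappa'$. This is impossible, because its function field is finite over $\kappa''(x_l)$.

\emph{Step 4: dimension.} Write a generic function as $g=\xi\cdot x+h$. By definition, $Z(G\otimes\cL(h/\varepsilon))=Z(G)-d\bar h$. Step 3, applied to this twist, shows that $Z(G)$ meets $d\bar g$ in a finite set. Hence $\dim Z(G)\le n$.
\end{proof}

\begin{theorem}\label{T:Sp}
There is a unique $n$-cycle $\Sp(G)=\Sp_{V,\varepsilon}(G)$ with integer coefficients, supported on the closure $\bar Z$ of $Z(G)$, such that
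\begin{equation}\label{E:Milnor}
\chi(\Phi_g(G)_a)=(\Sp(G),d\bar g)_a
\end{equation}
for every test function $g$ and every isolated point $a$ of $(d\bar g)^{-1}(\bar Z)$. It has the following properties.
\begin{enumerate}
\item[(i)] It is additive, \'etale local, compatible with extension of valued fields, and effective for perverse $G$. Multiplying $\varepsilon$ by a unit $u$ multiplies covectors by $\bar u$.
\item[(ii)] $\Sp(G\boxtimes G')=\Sp(G)\times\Sp(G')$.
\item[(iii)] If $\fX$ and $G$ are defined over an algebraically closed subfield of $V$, then $\Sp(G)=\CC(G)$.
\item[(iv)] Let $V'\subset V$ be as in \emph{($\Psi$2)}, with $\fX$ defined over $V'$ and $\varepsilon\in\fm'$. If $\varepsilon\in\fm$, then $\Sp_{V'}(G)$ is the specialization of $\Sp_V(G)$ along $\bar V'$. If $\varepsilon\notin\fm$, then $\Sp_{V'}(G)=\Sp_{\bar V'}(\Psi_VG)$.
\end{enumerate}
\end{theorem}
\begin{proof}
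Uniqueness is clear, so we may assume that \'etale coordinates are given. We first allow rational coefficients.

\emph{Step 1: the left side of \eqref{E:Milnor} depends only on $\bar g$.} Let $\bar g_0=\bar g_1$. Shrink $\fX$ so that $a$ is the only point of $(d\bar g_0)^{-1}(\bar Z)$. Apply Lemma~\ref{L:unif} to the family $G\otimes\cL((g_0+u(g_1-g_0))/\varepsilon)$ over the $u$-line $\bA^1_V$. Over $B'_\kappa$, the $M_i$ are ULA and supported on the section $a$. So their Euler characteristic at $a$ is a locally constant function on $B'_\kappa$.

By Stein factorization \cite[Tag 03H2]{St} and going-down, each connected component of $B'_\kappa$ contains a point above the generic point of $\bA^1_\kappa$. The function takes a single value at such points, since the extensions of the Gauss valuation are conjugate. It is therefore constant. Now compare $u=0$ with $u=1$.

\emph{Step 2: existence.} Let $\cG$ be a finite-dimensional linear family of functions containing the family \eqref{E:generic}. Let $g$ be its member at the Gauss point, over a valuation ring $V_1$. For an $n$-dimensional component $Z_\alpha$ of $\bar Z$, the pairs consisting of a point of $Z_\alpha$ and a member of $\cG_\kappa$ whose differential passes through it form an irreducible variety of dimension $\dim\cG_\kappa$. So the points of $Z_\alpha\cap d\bar g$ are finite in number and conjugate over $\kappa(\cG)$. These conjugations lift to the valued field. Hence a unique rational cycle $C_\cG$ satisfies \eqref{E:Milnor} for this $g$.

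Let $g_0\in\cG(V)$, and let $a$ be isolated for $g_0$. Choose a valuation of $\kappa_1$ centred at $\bar g_0\in\cG_\kappa$, and let $V_2\subset V_1$ be the composite. Over $V_1$, the complex $\Phi_g(G)$ has finite support. By ($\Psi$2) and conservation of number, we get over $V_2$
\[
\chi(\Phi_g(G)_a)=\sum_{a'\mapsto a}(C_\cG,d\bar g)_{a'}=(C_\cG,d\bar g_0)_a .
\]
Over $V_2$, the functions $g$ and $g_0$ have the same reduction. So Step 1 gives \eqref{E:Milnor} for $g_0$ and $C_\cG$.

The same holds over extensions of $V$. Taking $g_0$ to be a generic function \eqref{E:generic}, we see that $C_\cG$ is independent of $\cG$. Since $\cG$ can be chosen to contain any given function, this proves existence.

\emph{Step 3: properties.} Assertion (i) follows from \eqref{E:Milnor} and ($\Psi$1). For (ii), linear test functions give $Z(G\boxtimes G')\subset Z(G)\times Z(G')$. We then apply \eqref{E:Milnor} to a sum of generic functions on the two factors.

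For (iv), take $g$ generic over $V'$. If $\varepsilon\in\fm$, then $\Phi_g(G)$ has finite support over $V$. We conclude by ($\Psi$2), since specialization of cycles commutes with proper intersections (\cite[20.3]{Fu}, \cite{SV}). If $\varepsilon\notin\fm$, then $\cL(g/\varepsilon)$ is lisse on $\fX_V$, and we use ($\Psi$2) and ($\Psi$3).

For (iii), take a generic function with coefficients in a subfield of the valuation ring. Let $a$ be a point, and normalize $g(a)=0$. Let $N$ be the direct image of $G$ under the map induced by $g$ from the strict localization at $a$ to that of the $t$-line at $0$. Nearby cycles over a curve commute with all base changes \cite[2.1]{Or}, so $\Phi_g(G)_a=\Psi(N\otimes\cL(t/\varepsilon))_0$. This is Laumon's local Fourier transform. Its Euler characteristic is $-\mathrm{dimtot}\,\phi_a(G,g)$ by \cite[2.4.3]{La}. Saito's Milnor formula now gives (iii).

\emph{Step 4: integrality.} It suffices to find a function whose differential meets $Z_\alpha$ transversally at a general point. Let $Q\subset T_a\oplus T_a^*$ be the tangent space of $Z_\alpha$ there. Let $Q_1\subset T_a$ be its projection, and $Q_2\subset T_a$ the annihilator of $Q\cap T_a^*$. These two spaces have the same dimension.

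If a bilinear form pairs $Q_1$ and $Q_2$ perfectly, the graph of a general multiple of it is transversal to $Q$. Every symmetric form, alternating if $p=2$, is the Hessian of a quadratic polynomial. In a basis adapted to $Q_1\cap Q_2$, one finds such a form pairing $Q_1$ and $Q_2$ perfectly, unless $p=2$ and $Q_1=Q_2$ has odd dimension. In that case replace $G$ by $G\boxtimes\Lambda_{\bA^1}$. By (ii) and (iii), this changes the multiplicity only by a sign and raises $\dim Q_1$ by one.
\end{proof}

\subsection{Log-characteristic cycles}

\subsubsection{Setup}
Let $(X,D)$ be a smooth pair and $\F\in D^b_c(U)$. Put $S=\bA^m$, $T=\Gm^m$ and
\[
B=\{(x,s,t)\ :\ x\in X,\ s\in S,\ t_i\in\cO(D_i)|_x,\ s_it_i=1_{D_i}(x)\},
\]
where $1_{D_i}$ is the canonical section. In terms of local equations of the $D_i$, the relations read $x_i=s_it_i$. The map $B\to S$ is smooth of relative dimension $n$. Put $E=T^*(B/S)$, and let $G$ be the pull-back of $j_!\F$ to $B$. The torus $T$ acts by $u(s,t)=(us,u^{-1}t)$, and a further $\Gm$ scales the fibres of $E$.

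Write $\{s\ne0\}$ and $\{t\ne0\}$ for the open sets where all the $s_i$, respectively all the $t_i$, are nonzero. Both are $T$-torsors over $X$. On the first, $E$ is the pull-back of $T^*X$. On the second it is the pull-back of $T^*X(\log D)$, because $dt_i/t_i=dx_i/x_i$ relative to $S$. Let $\pi\colon E|_{t\neq0}\to T^*X(\log D)$ be the projection.

A \emph{test point} is a valued point $b=(s,\varepsilon)$ of $S\times\bA^1$ with nonzero coordinates. The fibre $B_s$ is a smooth $V$-model of $X_K$. If $\varepsilon\in\fm$, we put $C(b)=\Sp_{V,\varepsilon}(G|B_s)$, a cycle on the fibre of $E$ over $\bar s$. By Theorem~\ref{T:Sp}(i),
\begin{equation}\label{E:equiv}
C(ub)=\bar u\cdot C(b)\qquad\text{for }u\in(T\times\Gm)(V).
\end{equation}
For $w\in\R^m_{\ge0}$, let $C_w=C(z^w,z)$, over the field of Hahn series $\bar k((z^\R))$. This cycle is Galois invariant, so it is defined over $k$. Let $C_w^\circ$ be its restriction to $\{t\neq0\}$.

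\begin{definition}
The \emph{log-characteristic cycle} of $\F$ is
\[
\CL(\F)=\sum_{w\in\R^m_{\geq0}}\pi_*C_w^\circ .
\]
Here $\pi_*$ sends a subvariety to the closure of its image, multiplied by the degree, or to $0$ if the dimension drops. The sum is finite by Corollary~\ref{C:basic}.
\end{definition}

\subsubsection{Toric notation}
A smooth fan $\Sigma$ subdividing $\R^{m+1}_{\ge0}$ defines a toric modification $P\to S\times\bA^1$. For $\sigma\in\Sigma$, let $O_\sigma$ be the orbit, $P_\sigma$ its closure, and $T_\sigma\subset T\times\Gm$ its stabilizer. Let $e(\nu)$ denote the last coordinate of a vector $\nu$. A cone is \emph{at infinity} if $e$ vanishes on it, and \emph{finite} otherwise. Every test point has a centre on $P$. For $(z^w,z)$ it is the base point of the orbit $O_\sigma$ such that $(w,1)$ is interior to $\sigma$.

\begin{prop}\label{P:family}
Suppose that $\F$ is perverse. There is a fan $\Sigma$ with the following properties.
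\begin{enumerate}
\item[(i)] For each finite $\sigma$ there is an effective $(T\times\Gm)$-invariant cycle $\cC_\sigma$ on $E\times_SP_\sigma$, whose components dominate $P_\sigma$. If a test point $b$ has centre in $O_\sigma$, then $C(b)$ is the fibre of $\cC_\sigma$ at this centre.
\item[(ii)] If $\sigma$ is a facet of $\sigma'$, the intersection of $\cC_\sigma$ with the divisor $P_{\sigma'}$ is $\cC_{\sigma'}$.
\item[(iii)] If the centre of $b$ lies over the generic point of an orbit, then $\Psi(G|B_s)$ depends up to isomorphism only on this centre.
\end{enumerate}
\end{prop}
\begin{proof}
Cover $B$ by finitely many charts with \'etale coordinates over $S$. On one chart, let $\cG$ be the space of coefficients in \eqref{E:generic}. The complex $M=G\otimes\cL(g/\varepsilon)$ is ULA over the torus $T\times\Gm$ times $\cG$. Apply Lemma~\ref{L:unif} over $A=S\times\bA^1\times\cG$, obtaining $A'$.

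By flattening, we may assume that $A'$ is the normalization, in a normal field extension, of a normal projective modification $A_1\to A$. The automorphism group of the extension is transitive on geometric fibres. So the nearby cycles of $M$ at a valued point depend only on its centre on $A_1$.

Write $A_1$ as the blow-up of an ideal $(f_1,\dots,f_N)$. Choose $\Sigma$ so that the monomials in $s,\varepsilon$ occurring in the $f_i$ generate an invertible ideal on $P$. At the generic point of $O_\sigma\times\cG$, this ideal is generated by one monomial $\mu$, which occurs in some $f_i$. On $O_\sigma$, the quotients by $\mu$ of the monomials of $f_i$ are zero or are distinct characters. Hence $f_i/\mu$ is a unit there, and $P\times\cG\dashrightarrow A_1$ is defined at this point.

Refine $\Sigma$ to do this for all charts, and also for the complex $G$ on $B$. This gives (iii). It also shows that $C(b)$ depends only on the centre of $b$, when that centre is generic in its orbit. By \eqref{E:equiv}, the same holds for any centre. So the cycle at the base point of $O_\sigma$ is $T_\sigma$-invariant. Its translates form a family over $O_\sigma$, and we let $\cC_\sigma$ be the closure. This proves (i).

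Take a test point centred at the generic point of $O_\sigma$, and compose its valuation with any valuation of $\overline{k(O_\sigma)}$ centred in $O_{\sigma'}$, where $\sigma'\supset\sigma$. By Theorem~\ref{T:Sp}(iv), the generic fibre of $\cC_\sigma$ specializes to a fibre of $\cC_{\sigma'}$. All these cycles are effective, so the support of $\cC_\sigma$ has fibres of dimension at most $n$ over $P_\sigma$. If $\sigma$ is a facet of $\sigma'$, every component of $\cC_\sigma\cdot P_{\sigma'}$ therefore dominates $P_{\sigma'}$. Specializing along this divisor gives the multiplicities in (ii).
\end{proof}

For perverse $\F$, define a $(T\times\Gm)$-invariant cycle on $E$ by
\[
\cC=\sum_\nu e(\nu)\,\pr_*\cC_\nu ,
\]
where $\nu$ runs over the primitive generators of the finite rays of $\Sigma$.

\begin{corollary}\label{C:basic}
For any $\F$, only finitely many terms of $\CL(\F)$ are nonzero. The cycle $\CL(\F)$ is conical, additive and \'etale local, and it restricts to $\CC(\F)$ over $U$. If $\F$ is perverse, it is effective, and $\cC$ is the pull-back of $\CC(j_!\F)$ over $\{s\ne0\}$ and of $\CL(\F)$ over $\{t\ne0\}$.
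\end{corollary}
\begin{proof}
Additivity and \'etale localization hold term by term, so we may assume that $\F$ is perverse. If $(w,1)$ is interior to a cone $\sigma$ of dimension at least $2$, then $C_w$ is invariant under $T_\sigma\cap T$. This group has positive dimension, acts freely on $\{t\ne0\}$ and preserves $\pi$. So $\pi_*C^\circ_w=0$.

If $(w,1)$ lies on a ray $\nu$, then $T\to O_\nu$ is an isogeny of degree $e(\nu)$. Hence $e(\nu)\pr_*\cC_\nu$ is the push-forward of $T\times C_w$ under the action. Over $\{t\neq0\}$ this equals $\pi^*\pi_*C_w^\circ$.

Over $\{s\ne0\}$ only $w=0$ contributes, and $C_0=\CC(j_!\F)$ by Theorem~\ref{T:Sp}(iii). The terms of $\CL(\F)$ with $w\ne0$ lie over $D$. All the assertions follow.
\end{proof}

\subsection{Logarithmic index formula}

\begin{theorem}\label{T:index}
For every $\F\in D^b_c(U)$,
\[
0^!\CL(\F)=0^!\CC(j_!\F)\qquad\text{in }\CH_0(X).
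\]
If $X$ is proper, then $\chi_c(U,\F)=\deg 0^!\CL(\F)$.
\end{theorem}

The second assertion follows from the first and the ordinary index formula. That formula is \cite[Theorem 7.13]{Sa2} for projective $X$, and is proved in \cite{Abe,SXY} for proper $X$. For the first assertion we may assume that $\F$ is perverse. We use $T$-equivariant Chow groups \cite{EG}.

\subsubsection{Classes attached to cones}
For $I\subset\{1,\dots,m\}$, let $B_I\subset B$ be defined by $s_i=0$ for $i\in I$. It is the total space of the vector bundle $N=\bigoplus_{i\in I}\cO(D_i)$ over
\[
Y_I=\{s_i=t_i=0\text{ for }i\in I\}.
\]
The subtorus $T_I=\Gm^I$ acts trivially on $Y_I$.

Let $I(\sigma)$ be the set of $i$ such that $s_i$ vanishes on $P_\sigma$. Define classes in $\CH^T_*(B_{I(\sigma)})$ and $\CH^T_*(B_{I(\alpha)})$ by
\[
\gamma(\sigma)=0^!\pr_*\cC_\sigma\quad(\sigma\text{ finite}),\qquad
\gamma(\alpha)=\sum_\nu e(\nu)\,\gamma(\alpha+\nu)\quad(\alpha\text{ at infinity}).
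\]
In such sums, $\nu$ runs over the primitive generators of rays for which $\alpha+\nu$ is a cone of $\Sigma$ with facet $\alpha$. We omit push-forwards from the notation. Thus $\gamma(0)=0^!\cC$.

For a character $\chi$ of $T\times\Gm$, let $[\chi]$ be the first Chern class of $\chi|_T$. Its sign is chosen so that it is represented by the divisor of $\chi$. Taking this divisor on $\cC_\sigma$ and using Proposition~\ref{P:family}(ii), we get
\begin{equation}\label{E:rel}
[\chi]\,\gamma(\sigma)=\sum_\nu\langle\chi,\nu\rangle\,\gamma(\sigma+\nu)\qquad(\sigma\text{ finite},\ \chi\in\sigma^\perp).
\end{equation}

\begin{lemma}\label{L:rel}
Let $\alpha$ be at infinity, and let $\chi\in\alpha^\perp$ be a character of $T$. Then
\[
[\chi]\,\gamma(\alpha)=\sum_{e(\nu')=0}\langle\chi,\nu'\rangle\,\gamma(\alpha+\nu').
\]
\end{lemma}
\begin{proof}
For $e(\nu)>0$, apply \eqref{E:rel} to the cone $\alpha+\nu$ and the character $\chi^{e(\nu)}\varepsilon^{-\langle\chi,\nu\rangle}$:
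\[
e(\nu)[\chi]\,\gamma(\alpha+\nu)=\sum_{\nu'}\big(e(\nu)\langle\chi,\nu'\rangle-e(\nu')\langle\chi,\nu\rangle\big)\gamma(\alpha+\nu+\nu').
\]
Now sum over $\nu$. The terms with $e(\nu')>0$ cancel by antisymmetry, and the others give the formula.
\end{proof}

\begin{lemma}\label{L:mono}
Let $\alpha\neq0$ be at infinity, put $I=I(\alpha)$, and suppose that $\dim\alpha=|I|$. Then $\gamma(\alpha)=0$ in $\CH^T_*(B_I)$.
\end{lemma}
\begin{proof}
Choose an integral point $w$ in the interior of $\alpha$ with $\ell\nmid w_i$ for all $i\in I$. The orbit $O_\alpha$ has coordinates $\varepsilon$ and $s_l$ for $l\notin I$. Put $\kappa=\overline{k(O_\alpha)}$. Consider the test point over $\overline{\kappa((z))}$ given by these coordinates and by $s_i=z^{w_i}$ for $i\in I$. Put $\cH=\Psi(G|B_s)$, a complex on a fibre of $B_I$.

For a finite cone $\sigma=\alpha+\nu$, Theorem~\ref{T:Sp}(iv) identifies the generic fibre of $\cC_\sigma$ with $\Sp(\cH)$. Here the valuation of $\kappa$ extends that of the divisor $P_\sigma\subset P_\alpha$. We will show that $\gamma(\sigma)=0$.

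\emph{Step 1: two properties of $\cH$.} First, $u^*\cH\simeq\cH$ for all $u\in T_I(\kappa)$. This follows from Proposition~\ref{P:family}(iii), since $u$ does not move the centre.

Second, $\cH$ vanishes on the zero section of $N$. To see this, work locally on $X$ and let $X'\to X$ be the cover $x_i=u_i^{w_i}$, $i\in I$. The deformation of $X'$ to the normal cone of $\{u_I=0\}$ has coordinates $u_i=zv_i$. It maps to $B_s$ by $t_i=v_i^{w_i}$, and this map is finite flat of degree prime to $\ell$. So $\cH$ is a direct summand of the direct image of Verdier's specialization of $j_!\F|X'$. On the zero section, the specialization of a complex is the restriction of that complex \cite[\S8, (SP5)]{Ve}, which here is zero.

\emph{Step 2: d\'evissage.} Trivialize $N$ locally. We claim that the class of $\cH$ in the Grothendieck group is an integral combination of classes
\begin{equation}\label{E:product}
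\cH'\boxtimes\mathop{\boxtimes}_{i\in J_0}j_!\mathcal K_i\boxtimes\mathop{\boxtimes}_{i\in I-J_0}\delta_0,\qquad J_0\ne\emptyset .
\end{equation}
Here $\cH'$ lives on the fibre of $Y_I$, each $\mathcal K_i$ is a Kummer sheaf on $\Gm$, and $\delta_0$ is the skyscraper at the origin.

Stratify by the set $J_0$ of nonzero coordinates $t_i$, and take cohomology sheaves. We are reduced to a sheaf on $Y\times\Gm^{J_0}$ which is invariant under all translations. By noetherian induction we may shrink $Y$. The sheaf is then lisse, since its singular locus is invariant.

On a geometric generic coordinate line $\Gm$, the Galois cover defined by its monodromy has infinitely many automorphisms, namely the lifts of translations. That cover is therefore a copy of $\Gm$, and is a Kummer cover. So the sheaf is tame along the boundary of $(\mathbb P^1)^{J_0}$. Over the generic point of $Y$, its irreducible constituents are then external products with Kummer sheaves. This proves the claim.

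\emph{Step 3: the class vanishes.} For $J\subset I$, let $N_J\subset N$ be the corresponding subbundle. All cotangent bundles below are relative to the base. Given a cycle $C'$ on the cotangent bundle of $Y_I$, pull it back to $N_J$ and view it in $T^*N_J$. Let $[C']_J$ be its preimage in $T^*N|_{N_J}$. Locally, $[C']_J$ is the product of $C'$ with the conormal bundle of a coordinate subspace.

We have $\CC(\delta_0)=[T_0^*\bA^1]$, and $-\CC(j_!\mathcal K_i)$ is the sum of $[T^*_0\bA^1]$ and the zero section. By Theorem~\ref{T:Sp}(ii) and (iii), the spectral cycle of \eqref{E:product} is
\[
(-1)^{|J_0|}\sum_{J\subset J_0}[\Sp(\cH')]_J .
\]
Since $\sum_{J\subset J_0}(-1)^{|J|}=0$, it follows that
\[
\cC_\sigma=\sum_J[C_J]_J\qquad\text{with}\qquad\sum_J(-1)^{|J|}C_J=0 .
\]
The cycles $C_J$ are determined by the components of $\cC_\sigma$. So they glue, they are defined over $k$, and they are $T$-invariant. Let $q\colon N\to Y_I$ be the projection. Then
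\[
0^![C_J]_J=c_{\rm top}(N_{I-J})\,c_{\rm top}(N_J^\vee)\cap q^*0^!C_J=(-1)^{|J|}c_{\rm top}(N)\cap q^*0^!C_J .
\]
Summing over $J$ gives $\gamma(\sigma)=0$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{T:index}}
We first show that $\gamma(\alpha)=0$ in $\CH^T_*(B_{I(\alpha)})$ for every $\alpha\ne0$ at infinity, by descending induction on $\dim\alpha$. Put $I=I(\alpha)$. By Lemma~\ref{L:mono} we may assume that $\dim\alpha<|I|$. Choose a primitive character $\chi\in\alpha^\perp$ of $T_I$. Lemma~\ref{L:rel} and the induction hypothesis give $[\chi]\gamma(\alpha)=0$.

Put $\tau_i=[s_i]$. Since $T_I$ acts trivially on $Y_I$, we have
\[
\CH^T_*(B_I)\simeq\CH_*^{T/T_I}(Y_I)[\tau_i:i\in I],
\]
up to a shift of degree. After a change of basis, $[\chi]$ is one of the variables, so it acts injectively. Thus $\gamma(\alpha)=0$. Now Lemma~\ref{L:rel} for $\alpha=0$ gives
\begin{equation}\label{E:tau}
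\tau_i\,\gamma(0)=0\qquad(1\le i\le m).
\end{equation}

For $0\le r\le m$, the open set where $t_1,\dots,t_r,s_{r+1},\dots,s_m$ are nonzero is a $T$-torsor over $X$. On it, $\gamma(0)$ defines a class $\gamma_r\in\CH_0(X)$. By Corollary~\ref{C:basic}, $\gamma_0=0^!\CC(j_!\F)$ and $\gamma_m=0^!\CL(\F)$. It remains to show that $\gamma_{r-1}=\gamma_r$.

Restrict to the open set where $t_1,\dots,t_{r-1},s_{r+1},\dots,s_m$ are nonzero, and divide by the factors of $T$ other than the $r$-th. We obtain the smooth $\Gm$-variety
\[
B^{(r)}=\{(x,s_r,t_r):s_rt_r=1_{D_r}(x)\}\xrightarrow{\ f\ }X
\]
and a class $\gamma\in\CH^n_{\Gm}(B^{(r)})$. Let $\iota$ be the inclusion of the divisor $\{t_r=0\}=D_r\times\bA^1$. The class $\gamma-f^*\gamma_r$ vanishes on $\{t_r\ne0\}$. So it equals $\iota_*\beta$ for some $\beta\in\CH^*(D_r)[\tau_r]$.

We have $\iota^*f^*\gamma_r=0$, because $\CH^n(D_r)=0$. Therefore $\iota^*\gamma=(D_r-\tau_r)\beta$. By \eqref{E:tau}, $\tau_r(D_r-\tau_r)\beta=0$, and so $\beta=0$. Hence $\gamma=f^*\gamma_r$. Restricting to $\{s_r\neq0\}$ gives $\gamma_{r-1}=\gamma_r$. \qed

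\section{Ramification along the boundary}

From now on $\F$ is lisse of rank $d$ on $U$. We put $c_w=(-1)^nC_w^\circ$, an effective cycle, and write $[0]$ for the zero section.

\subsection{Variation of spectral cycles}

\subsubsection{Two rules}\label{SS:rules}
Use local equations $x_i$ of the $D_i$ and a basis of $\Omega^1_X(\log D)$, with fibre coordinates $\xi$. Apply Theorem~\ref{T:Sp}(iv) to the test points $(z^w\lambda^\delta,z)$ and $(z^w,z\lambda^{\pm1})$, where the valuation of $\lambda$ is positive and infinitely smaller than that of $z$. By Proposition~\ref{P:family} we obtain two rules.
\begin{itemize}
\item[(V1)] For small $\delta$, the cycle $c_{w+\delta}$ is the limit of $c_w$ as $\lambda\to0$, in the coordinates $\lambda^{-\delta}t$. Here $t_i=x_i$ if $w_i=0$. In particular, consider the monomial valuation giving $t_i$ the value $\delta_i$. The generic fibre of $c_{w+\delta}$ consists of the reductions of those points of the generic fibre of $c_w$ which are integral for it.
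\item[(V2)] For small $\eta>0$, the cycles $c_{(1-\eta)w}$ and $c_{(1+\eta)w}$ are the limits of $c_w$ under $\xi\mapsto\lambda\xi$, as $\lambda\to0$ and as $\lambda\to\infty$ respectively.
\end{itemize}
Since $c_0=d[0]$, we have $c_w=d[0]$ for all $w$ near $0$.

Fix a point $y\in D$, not necessarily closed. Let $I$ index the components of $D$ through $y$, and let $W$ be the strict localization of $D_I$ at $y$. For $w\in\R^I_{>0}$ we regard $c_w$ as a cycle on $A\times\bA^n$, where $A=W\times\Gm^I$. Let $\deg(w)$ be its generic degree over $A$.

By (V1), $\deg$ is upper semicontinuous on $\R^I_{>0}$. By (V2), $\deg((1-\eta)w)=\deg(w)$, while $\deg((1+\eta)w)$ is the multiplicity of $[0]$ in $c_w$. So $\deg$ is nonincreasing along rays.

\begin{lemma}\label{L:finite}
Suppose that $c_{(1-\eta)w}=h[0]$ over $A$ for small $\eta>0$. Then $c_w$ is finite of degree $h$ over $A$. Moreover, there is a finite set $\mathcal M\subset\mathbb Z^I$ such that, for small $\delta$:
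\begin{enumerate}
\item[(i)] $\deg(w+\delta)=h$ if and only if $\langle\mu,\delta\rangle\ge0$ for all $\mu\in\mathcal M$;
\item[(ii)] if $\langle\mu,\delta\rangle=0$ for all $\mu\in\mathcal M$, then $c_{w+\delta}=c_w$.
\end{enumerate}
\end{lemma}
\begin{proof}
The limit as $\lambda\to0$ contains the cone over the points at infinity of the closure of $c_w$ in $A\times\mathbb P^n$. So there are no such points, and $c_w$ is finite over $A$. Its components dominate $A$ for reasons of dimension.

Form the polynomial $\prod_\xi(\Theta-\langle v,\xi\rangle)$ in indeterminates $\Theta$ and $v$, where $\xi$ runs over the generic fibre. It determines $c_w$. As $A$ is normal, its coefficients are Laurent polynomials in $t$ over $\cO(W)$. Let $\mathcal M$ be the set of exponents of $t$ that occur.

All the points $\xi$ are integral for a valuation exactly when this polynomial is. In that case the limit cycle is finite, and its polynomial is the reduction. Now apply (V1).
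\end{proof}

\subsection{Refined Swan conductors}

\subsubsection{Recollection}\label{SS:rsw}
Let $K_j$ be the henselization of the function field of $X$ at $D_j$, and $F_j$ its residue field. The representation $M$ of $\mathrm{Gal}(\bar K_j/K_j)$ defined by $\F$ has logarithmic slopes $r_{1j}\ge\dots\ge r_{dj}\ge0$. Its part of slope $r>0$ is a sum of pieces $M_\chi$ stable under wild inertia, indexed by characters $\chi$ of the $r$-th graded ramification group. Each $\chi$ has a refined Swan conductor
\[
x_j^{-r}\theta_\chi,\qquad0\neq\theta_\chi\in\Omega^1_X(\log D)\otimes\bar F_j .
\]

We use the following description, from \cite[\S1]{Sa1} and \cite[\S6]{AS}. Let $r>0$ be rational and at least $r_{1j}$. Extend $x_j$ to \'etale coordinates at the generic point of $D_j$. Let $\mathbb D$ be the henselization along its special fibre of affine $n$-space over the integers of $\bar K_j$. Map it to $X$ by
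\[
x_j\mapsto x_j(1+x_j^rv_j),\qquad x_l\mapsto x_l+x_j^rv_l\quad(l\ne j).
\]
Then the pull-back of $\F$ extends to a lisse sheaf on $\mathbb D$. The monodromy of its special fibre is trivial on the part of $M$ of slope $<r$. For $\chi$ of slope $r$, it acts on $M_\chi$ through the character of $\cL(-\langle\theta_\chi,v\rangle)$. The sign is a convention, which affects none of the results.

\begin{prop}\label{P:axis}
Let $r>0$ and $w=e_j/r$. The generic fibre of $c_w$ is
\[
\#\{i:r_{ij}<r\}\cdot[0]+\sum_{\chi\text{ of slope }r}\rank(M_\chi)\,[t_j^{-r}\theta_\chi].
\]
\end{prop}
\begin{proof}
Both sides are piecewise constant in $r$ with rational breaks, so we may assume that $r$ is rational. After \'etale localization at the generic point of $D_j$, we may assume that $\F$ has one slope $r_0$, and that its characters form one orbit under inertia.

It suffices to show that, for $r\ge r_0$, the generic fibre is supported on the points listed. Indeed, \ref{SS:rules} then shows that its degree is $d$ for $r\ge r_0$ and $0$ for $r<r_0$. For $r=r_0$ the listed points are conjugate, so they have equal multiplicities.

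Let $\fX$ be the open set $\{t\neq0\}$ in $B_s$, for the test point $(z^w,z)$. Let $\cO$ be its strict localization at a generic point of the special fibre. The fraction field of $\cO$ contains a maximal tame extension of $K_j$. So $\F$ splits over it into pieces $\F_\chi$; we take a single piece if $r_0=0$. Put $\theta=t_j^{-r}\theta_\chi$ if $r=r_0$, and $\theta=0$ otherwise.

Let $\mathbb D_\cO$ be the henselization of $\bA^n_\cO$ along its special fibre. It has two maps to $\fX$: the structure map $p_1$, and the map $p_2$ given by
\[
t_j\mapsto t_j(1+\varepsilon v_j),\qquad x_l\mapsto x_l+\varepsilon v_l .
\]
Since $\varepsilon=z=(x_j/t_j)^r$, the map $p_2$ is that of \ref{SS:rsw}, with $v$ rescaled by $t_j^{-r}$.

The coordinates of $\theta$ are purely inseparable over the residue field of $\cO$. So $\cL(-\langle\theta,v\rangle)$ lifts to a lisse sheaf $\mathcal N$ on $\mathbb D_\cO$. By \ref{SS:rsw}, the sheaf $p_2^*\F_\chi\otimes\mathcal N^{-1}$ is constant on the geometric generic fibre of $\mathbb D_\cO$, which is connected. It is therefore pulled back from the fraction field of $\cO$. Restricting to $v=0$, we find
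\[
p_2^*\F_\chi\simeq p_1^*\F_\chi\otimes\mathcal N .
\]

This isomorphism spreads out to the generic fibre of an \'etale neighbourhood of $\fX'_\kappa\times\bA^n$ in $\fX'\times\bA^n$, for some $\fX'$ \'etale over $\fX$. There $p_1$ and $p_2$ are smooth, and they agree on the special fibre. Let $g$ be linear in the coordinates, over any extension of $V$. Then $(p_2^*g-p_1^*g)/\varepsilon$ is regular, with reduction $\langle d\bar g,v\rangle$. Taking nearby cycles gives
\[
p_1^*\Phi_g(\F_\chi)\simeq p_1^*\Phi_g(\F_\chi)\otimes\cL(\langle d\bar g-\theta,v\rangle).
\]
Restricting to $\{a\}\times\bA^n$, we see that $\Phi_g(\F_\chi)_a=0$ unless $d\bar g(a)=\theta(a)$. By Proposition~\ref{P:Z}, this is the required bound on the support.
\end{proof}

\subsection{Cleanliness condition}

\begin{definition}\label{D:clean}
The \emph{slope divisors} of $\F$ are the $\mathbb Q$-divisors $R_i=\sum_jr_{ij}D_j$. They satisfy $R_1\ge\dots\ge R_d$. Write $x^{R_i}=\prod_jx_j^{r_{ij}}$.

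We say that $\F$ satisfies \emph{Xiao's condition} at $y\in X$ if the following holds for each $D_j$ through $y$. The refined Swan conductors along $D_j$, counted with multiplicities $\rank M_\chi$, can be numbered as
\[
x^{-R_i}\theta_{ij},\qquad\text{for the indices $i$ with }r_{ij}>0,
\]
in such a way that the coordinates of each $\theta_{ij}$ in a local basis of $\Omega^1_X(\log D)$ are integral over $\cO^{\rm sh}_{D_j,y}$ and generate the unit ideal of the integral closure.

We say that $\F$ is \emph{clean} at $y$ if, on an \'etale neighbourhood of $y$, it is a direct sum of sheaves satisfying Xiao's condition at $y$.
\end{definition}

\begin{remark}\label{R:clean}
The first condition is the transcription of the cleanliness condition of \cite{Xi}. Both conditions pass to generizations of $y$, and both hold at the generic points of $D$.

A sheaf which is clean in the sense of \cite[1.11]{AS} is clean in our sense. Indeed, it is \'etale locally a sum of isoclinic clean sheaves. For such a sheaf all the $R_i$ are equal to one divisor $R$. After a faithfully flat log smooth base change, the forms $\theta_{ij}$ are generic points of its Fourier dual support. That support is finite over $R$ and avoids the zero section \cite[1.9, 1.11]{AS}, which gives Xiao's condition.
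\end{remark}

\section{Main theorem}

\subsection{Statement of the main theorem}

\begin{definition}
Let $L_\chi$ be the line spanned by $\theta_\chi$, and $r_\chi$ the slope of $\chi$. Let $\CC'_j(\F)$ be the $n$-cycle on $T^*X(\log D)|_{D_j}$ whose components dominate $D_j$ and whose geometric generic fibre is $\sum_\chi r_\chi\rank(M_\chi)[L_\chi]$. Put
\[
\CC'(\F)=d\,[0]+\sum_j\CC'_j(\F).
\]
The cycle of \cite{Ka}, \cite{Sa1} and \cite[1.12]{AS} is $(-1)^n\CC'(\F)$, with signs normalized as in \cite{Sa1}.
\end{definition}

\begin{theorem}\label{T:main}
Let $(X,D)$ be a smooth pair, and let $\F$ be a lisse sheaf on $U$. The cycle
\[
(-1)^n\CL(\F)-\CC'(\F)
\]
is effective. It lies over the set of points where $\F$ is not clean, all of which have codimension at least $2$ in $X$. In particular, if $\F$ is clean, then $\CL(\F)=(-1)^n\CC'(\F)$.
\end{theorem}

\begin{corollary}[Conjecture of Abbes and Saito]\label{C:AS}
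Let $\Lambda$ be a finite local $\mathbb Z_\ell$-algebra. Let $\F$ be a lisse sheaf of free $\Lambda$-modules on $U$ which is clean in the sense of \cite{AS}. Then the cohomological characteristic class $C(j_!\F)\in H^0(X,K_X)$ is the class of $(-1)^n\,0^!\CC'(\F)$. If $X$ is proper, then
\[
\chi_c(U,\F)=(-1)^n\deg0^!\CC'(\F).
\]
\end{corollary}
\begin{proof}
The cycles $\CC$ and $\CC'$, and the Euler characteristic, depend only on the reduction of $\F$ to the residue field of $\Lambda$. By Remark~\ref{R:clean} and Theorems~\ref{T:index} and~\ref{T:main}, we have $0^!\CC(j_!\F)=(-1)^n0^!\CC'(\F)$ in $\CH_0(X)$. The cycle class of the left side is $C(j_!\F)$, by \cite{YZ} for quasi-projective $X$ and by \cite{SXY} in general.
\end{proof}

\begin{corollary}\label{C:EP}
If $X$ is proper and $\F$ satisfies Xiao's condition at every point, then \eqref{E:EP} holds.
\end{corollary}
\begin{proof}
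Fix $j$, a slope $r>0$ along $D_j$, and a common denominator $N$ of all slopes. Take a finite normal cover $\tilde D\to D_j$ over which the refined Swan conductors are defined. By Xiao's condition, each $L_\chi$ of slope $r$ extends to a line subbundle of $\Omega^1_X(\log D)|_{\tilde D}$. Moreover $L_\chi^{\otimes N}\simeq\cO(-NrD_j-A_\chi)$ for a Cartier divisor $A_\chi$ on $\tilde D$. Locally, the $A_\chi$ with their multiplicities are a permutation of the pull-backs of the divisors $N(R_i-rD_j)$ with $r_{ij}=r$.

Suppose that two Cartier divisors $A,A'$ are locally comparable. Then their minimum and maximum are Cartier. Also $A-\min$ and $A'-\min$ have disjoint supports, so $A\cdot A'=\min\cdot\max$. Sorting the $A_\chi$ therefore does not change symmetric functions of their classes.

Put $c=c(\Omega^1_X(\log D))$. Since $0^![L_\chi]$ is the $0$-dimensional part of $c\cdot c(L_\chi)^{-1}\cap[\tilde D]$, we get
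\[
\deg0^!\CC_j'(\F)=\sum_i\deg\big(c\cdot r_{ij}D_j\cdot(1-R_i)^{-1}\big).
\]
Now sum over $j$, add $d\deg c$, and use $1+R_i(1-R_i)^{-1}=(1-R_i)^{-1}$.
\end{proof}

\begin{example}
Let $X=(\mathbb P^1)^2$, $U=\Gm^2$ and $\F=\cL(x_1^{-a}+x_2^{-b})$, where $a,b>0$ are prime to $p$. This sheaf is not clean at the origin. By Theorem~\ref{T:Sp}(ii), the term $w=(1/a,1/b)$ contributes $ab$ times the fibre of $T^*X(\log D)$ there. We have $0^!\CC'(\F)=0$, and this fibre accounts for $\chi_c(U,\F)=ab$.
\end{example}

\subsection{Overview of the proof}
We deduce Theorem~\ref{T:main} from a local calculation. Keep the notation $y,I,W,A$ of \ref{SS:rules}. For $w\in\R^I$, put $\langle R_i,w\rangle=\sum_{j\in I}r_{ij}w_j$.

\begin{prop}\label{P:local}
Suppose that $\F$ satisfies Xiao's condition at $y$. For all $w\in\R^I_{>0}$, we have over $A$
\begin{equation}\label{E:local}
c_w=\#\{i:\langle R_i,w\rangle<1\}\cdot[0]+\sum_{\langle R_i,w\rangle=1}[t^{-R_i}\bar\theta_i].
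\end{equation}
Here $\bar\theta_i$ is the restriction of $\theta_{ij}$ to a finite cover of $W$, for some $j\in I$ with $r_{ij}>0$. The right side denotes the cycle which is finite over $A$ and has this generic fibre.
\end{prop}

\subsubsection{Proof of Theorem~\ref{T:main}}
Let $y$ be a clean point. We compare the components of $(-1)^n\CL(\F)$ and $\CC'(\F)$ whose generic point lies over $y$. They agree if $y\in U$, so assume that $y\in D$. Both cycles are additive and \'etale local, so we may assume Xiao's condition. Only the terms with $w\in\R^I_{>0}$ contribute such components.

If $|I|\ge2$, each component of \eqref{E:local} is invariant under a subtorus of $\Gm^I$ of positive dimension. So $\pi_*$ kills it.

If $I=\{j\}$, all components of \eqref{E:local} dominate $W$. So there is no contribution unless $y$ is the generic point of $D_j$. In that case, the branch $t\mapsto t^{-r}\theta_\chi$ contributes $r[L_\chi]$, as one sees by substituting $t=u^N$ for a denominator $N$ of $r$. The total is $\CC'_j(\F)$.

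The generic points of $X$ and of $D$ are clean. So the difference of the two cycles is the sum of the remaining components of the effective cycle $(-1)^n\CL(\F)$. Their generic points lie over points which are not clean, and no specialization of such a point is clean. \qed

\subsection{Local calculation in the clean case}
We now prove Proposition~\ref{P:local}. From here on, the $R_i$ are regarded as linear forms on $\R^I$.

\subsubsection{Near the axes}\label{SS:near}
Let $j\in I$ and $w_0=e_j/r$. We claim that \eqref{E:local} holds on the generic fibre for all $w=w_0+\delta\in\R^I_{>0}$ with $\delta$ small, where $\bar\theta_i$ is the restriction of $\theta_{ij}$.

By Proposition~\ref{P:axis}, the nonzero points of the generic fibre of $c_{w_0}$ are
\[
t_j^{-r}\prod_{l\ne j}x_l^{-r_{il}}\cdot\theta_{ij},\qquad\text{for }r_{ij}=r.
\]
The centre of the monomial valuation in (V1) is the generic point of $D_I$, which specializes to $y$. By Xiao's condition, $\theta_{ij}$ has valuation $0$. So the point above has valuation $-\langle R_i,\delta\rangle=1-\langle R_i,w\rangle$. For $r_{ij}\ne r$, the sign of $1-\langle R_i,w\rangle$ is that of $r-r_{ij}$. The claim now follows from (V1).

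\subsubsection{Induction on the slopes}
Let $a=0$, or let $a$ be an index with $R_a\neq0$ such that $a=d$ or $R_a\ne R_{a+1}$. Consider the following statement.
\begin{itemize}
\item[$(\ast_a)$] For each $w\in\R^I_{>0}$, we have $c_{\rho w}=(d-a)[0]$ for $\rho$ slightly larger than $1/\langle R_a,w\rangle$.
\end{itemize}
For $a=0$ we read $\langle R_0,w\rangle=\infty$, and the statement holds by \ref{SS:rules}.

Assume $(\ast_a)$. If $a=d$, then $c_w=0$ whenever $\langle R_d,w\rangle>1$, by (V2), and the induction is complete. Otherwise put $R=R_{a+1}$ and
\[
\Omega=\{w\in\R^I_{>0}:\deg(w)\ge d-a\}.
\]
This set is closed in $\R^I_{>0}$, is stable under $w\mapsto\rho w$ for $0<\rho\le1$, and contains all small $w$.

\emph{Step 1: $\Omega$ is convex.} Follow a ray beyond the hyperplane $\langle R_a,w\rangle=1$. The cycle $c_w$ starts as $(d-a)[0]$. At the first point where it differs, if there is one, it is finite of degree $d-a$ by Lemma~\ref{L:finite}. It is not supported on the zero section there, so the degree drops immediately afterwards. Hence this point is the last point of $\Omega$ on the ray.

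Consequently, Lemma~\ref{L:finite} applies with $h=d-a$ at every $w\in\Omega$ with $\langle R_a,w\rangle>1$. It shows that $\Omega$ is a convex polyhedral cone with vertex $w$, in a neighbourhood of $w$. If $c_w=(d-a)[0]$, then $w$ is interior to $\Omega$. By $(\ast_a)$ and scaling, the points with $\langle R_a,w\rangle\le1$ are interior as well.

Now let $\Gamma$ be a closed convex cone contained in $\R^I_{>0}\cup\{0\}$. The set $(\Omega\cup\{0\})\cap\Gamma$ is closed, connected and locally convex. By the Tietze--Nakajima theorem, such a set is convex. So $\Omega$ is convex.

\emph{Step 2: $\Omega=\{w:\langle R,w\rangle\le1\}$.} By \ref{SS:near}, these two sets agree near every nonzero point of every coordinate axis. By convexity, $\Omega$ contains $\{\langle R,w\rangle<1\}$, and hence its closure in $\R^I_{>0}$.

If $R\neq0$, choose $j\in I$ with $r=r_{a+1,j}>0$. Near $e_j/r$, the boundary of $\Omega$ contains an open piece of the hyperplane $\langle R,w\rangle=1$. This is then a supporting hyperplane, which gives the opposite inclusion.

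Together with Step 1, this shows that $c_w=(d-a)[0]$ whenever $\langle R,w\rangle<1<\langle R_a,w\rangle$. If $R=0$, the induction is complete.

\emph{Step 3: the cycle on the hyperplane.} Let $R\ne0$ and $\langle R,w\rangle=1$. By Step 2, the cone of Lemma~\ref{L:finite}(i) is the half-space $\langle R,\delta\rangle\le0$. So every $\mu\in\mathcal M$ is proportional to $R$. By Lemma~\ref{L:finite}(ii), $c_w$ is locally constant on the connected set $\{w\in\R_{>0}^I:\langle R,w\rangle=1\}$, and hence constant.

We may therefore compute it near $e_j/r$. It is finite over $A$, and \ref{SS:near} gives its generic fibre. Thus
\[
c_w=(d-a')[0]+\sum_{a<i\le a'}[t^{-R}\bar\theta_i],
\]
where $a'$ is the largest index with $R_{a'}=R$. This is \eqref{E:local} on the hyperplane.

By Xiao's condition, the $\bar\theta_i$ vanish nowhere. So the components of the sum over $i$ are disjoint from the zero section. By (V2), $c_{(1+\eta)w}=(d-a')[0]$ for small $\eta>0$, which is $(\ast_{a'})$. Continuing the induction proves \eqref{E:local} for all $w$. \qed

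\end{document}
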